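\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcounter{paraga}[section]
\newcommand{\paraga}{\medskip\stepcounter{paraga}\noindent{\bf\arabic{paraga}.}\ }
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}
\def\cB{\mathcal B}\def\cJ{\mathcal J}\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cT{\mathcal T}

\title{\textbf{Unstable elliptic equilibria and invariant tori\\ for analytic Hamiltonians\\ with three or more degrees of freedom}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an analytic integrable Hamiltonian with $n\geq 3$ degrees of freedom, near an invariant torus or near an elliptic equilibrium with indefinite quadratic part. We prove that an arbitrarily small analytic perturbation makes the torus or the equilibrium Lyapunov unstable without changing its frequency. Under a mild twist condition, the perturbation vanishes to any prescribed order. For equilibria, density of instability among integrable Hamiltonians was known for $n\geq 5$, and the bound $n\geq3$ is optimal. We also give an explicit unstable equilibrium with three degrees of freedom for every indefinite frequency, Diophantine or not.
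\end{abstract}

\section{Introduction and results}

\paraga Let $\T^n=\R^n/\Z^n$. We treat two phase spaces together:
\begin{itemize}
\item[(E)] $\cM=\R^{2n}\simeq\C^n$, with action-angle variables given by $z_j=\sqrt{I_j}\,e^{2\pi i\theta_j}$;
\item[(T)] $\cM=\T^n\times\R^n$, with coordinates $(\theta,I)$.
\end{itemize}
The equations of motion are $\dot\theta=\partial_IH$, $\dot I=-\partial_\theta H$, and we set $\cT=\{I=0\}$. If $H=\omega\cdot I+o(|I|)$ is real-analytic near $\cT$, then $\cT$ is an elliptic equilibrium in case (E) and an invariant Lagrangian torus in case (T). The vector $\omega$ is its frequency.

\begin{definition}
The set $\cT$ is Lyapunov unstable if, for some $\rho_0>0$, every neighbourhood of $\cT$ contains a point whose forward orbit leaves $\{|I|\leq\rho_0\}$.
\end{definition}

The direction of time does not matter here. Indeed, suppose the forward orbit $O$ of an open neighbourhood stays in $\{|I|\leq\rho_0\}$. The flow maps $O$ onto subsets of $O$ of full volume, so $\overline O$ is invariant in both directions.

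There are two classical obstructions to instability (see \cite{AKN06}). An equilibrium is stable when all the $\omega_j$ have the same sign. When $n=2$, under a twist condition, KAM tori separate the energy levels and $\cT$ is again stable. For $n\geq3$, Arnold conjectured that equilibria with indefinite quadratic part are generically unstable (\cite{Arn94}).

In the $C^\infty$ class, Douady showed that a non-degenerate Birkhoff normal form does not prevent instability (\cite{Dou88}); see \cite{FS20} for tori in the Gevrey class. These constructions use compactly supported perturbations. In the analytic class, the closest results are the following.
\begin{itemize}
\item Fayad (\cite{Fay23}) constructed unstable equilibria for every non-resonant indefinite frequency when $n\geq4$, and for some Liouville frequencies when $n=3$. This leaves open the Diophantine case for $n=3$.
\item Farr\'e and Fayad (\cite{FF22}) constructed unstable tori for $n\geq3$. Their Hamiltonians are far from convex in the actions.
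\item Fayad, Paradela, Saprykina and Seara (\cite{FPSS26}) recently proved that, for $n\geq5$, Lyapunov instability is dense among locally integrable analytic Hamiltonians with an indefinite elliptic equilibrium.
\end{itemize}
Our purpose is to settle the remaining dimensions $n=3$ and $n=4$, with an arbitrary frequency. The proof works for all $n\geq3$ and applies to tori as well.

\paraga Let $h=h(I)$ be real-analytic near $0\in\R^n$, with
\[ h(0)=0,\qquad \omega=\nabla h(0)\neq0,\qquad Q=\nabla^2h(0). \]
We regard $h$ as a function on $\cM$. Let $V$ be any bounded open neighbourhood of $\cT$ in the complexification of $\cM$ on which $h$ is holomorphic and bounded, and let $|\,.\,|_V$ be the supremum norm on $V$. We use two assumptions:
\begin{itemize}
\item[(A1)] in case (E), $\omega$ has a positive and a negative component;
\item[(A2)] the restriction of the quadratic form $Q$ to $\omega^\perp$ has rank at least $2$.
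\end{itemize}
For $n=3$, (A2) is iso-energetic non-degeneracy. For $n\geq4$ it is weaker than both iso-energetic and Kolmogorov non-degeneracy. No arithmetic condition is imposed on $\omega$.

\begin{theorem}\label{thm1}
Let $n\geq3$ and assume (A1) and (A2). For every $\varepsilon>0$ and every integer $m\geq2$, there is a real-analytic function $f$, holomorphic on $V$, such that
\[ |f|_V<\varepsilon,\qquad f=O(|I|^m), \]
and $\cT$ is Lyapunov unstable for $H=h+f$. The constant $\rho_0$ depends only on $h$ and $V$.
\end{theorem}

In case (T) one may take $h=\omega\cdot I+\frac12 I\cdot I$ with $\omega$ Diophantine. This gives an unstable KAM torus for an analytic Hamiltonian which is strictly convex in the actions. We know of no earlier example of this kind.

The first corollary is the density statement, now in the optimal range of dimensions.

\begin{corollary}\label{cor1}
Let $n\geq3$ and assume only (A1). Then $h$ is a uniform limit on $V$ of real-analytic Hamiltonians for which $\cT$ has frequency $\omega$ and is Lyapunov unstable.
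\end{corollary}

The second says that no finite jet of a non-degenerate analytic Hamiltonian guarantees stability.

\begin{corollary}\label{cor2}
Let $n\geq3$ and let $H=\omega\cdot I+o(|I|)$ be real-analytic, with $\omega$ non-resonant in case (E) and Diophantine in case (T). Assume that its Birkhoff normal form satisfies (A1) and (A2). Then for every $m\geq 2$ there is a Hamiltonian $\tilde H=H+O(|I|^m)$, real-analytic near $\cT$, for which $\cT$ is Lyapunov unstable.
\end{corollary}

\paraga Our starting point is an idea of Bounemoura (\cite{Bou12}, inspired by an example in \cite{Sev03}). He replaces a frequency by nearby resonant vectors $v_j$, obtained from rational approximations $p_j/q_j$. One-phase averaging then isolates the resonant harmonics, and a single one of them makes the actions drift. This produces a sequence of unstable Hamiltonians, each with its own frequency and its own coupling constant.

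To get Lyapunov instability, the whole sequence must fit into one analytic Hamiltonian. In \cite{Fay23} this is done by letting conserved actions play the role of the parameters, and each parameter costs one degree of freedom. Our observation is that \emph{the energy itself can be the coupling constant}, at no cost in dimension. The simplest outcome is the following example.

\begin{theorem}\label{thm2}
Let $\omega\in\R^3$ with $\omega_1>0>\omega_2$. Let $(p_j/q_j)_{j\geq1}$ be positive rationals in lowest terms, strictly increasing to $-\omega_2/\omega_1$. Then
\[ H=\frac{\omega\cdot I+I_2I_3}{1+S},\qquad S=\sum_{j\geq1}2^{-j-1}\,\mathrm{Im}\big(z_1^{p_j}z_2^{q_j}\big), \]
is real-analytic on $\{I_1<1,\ I_2<1\}\subset\R^6$, and the origin is a Lyapunov unstable elliptic equilibrium of frequency $\omega$.
\end{theorem}

When $h$ has twist, a single resonant harmonic produces only small oscillations. So for Theorem~\ref{thm1} we take
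\begin{equation}\label{form}\tag{$*$}
H=\frac{h+P}{1+S}.
\end{equation}
The function $P$ depends on two angles and creates hyperbolic orbits along all the resonances $p/q$ close to a fixed frequency ratio. The function $S$ depends on a third angle and produces a drift along these resonances. On the level $\{H=\mu\}$ the effect of $S$ has size $\mu$, and $\mu$ can be chosen after the resonance. Hence no exponentially small quantity has to be estimated.

The other ingredients are known. The drift follows Arnold's transition chains (\cite{Arn64}), described by a scattering map as in \cite{DLS08}. Following minimizing periodic orbits through a generic one-parameter family is an idea of Mather (\cite{Mat04}, see also \cite{BKZ16}). The use of smooth perturbations to obtain analytic genericity appears in \cite{BT86} and \cite{GT17}.

\paraga Section~\ref{proofs} contains the proofs, beginning with Theorem~\ref{thm2}, and Section~\ref{comments} discusses what remains open. We use freely the standard theory of hyperbolic periodic points: smooth dependence of their invariant manifolds on the map, the inclination lemma and the Birkhoff--Smale theorem (see \cite{KH95}). The facts we need from Aubry--Mather theory are stated below. The letter $C$ denotes positive constants whose value may change.

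\section{Proof of the results}\label{proofs}

\paraga Both theorems rest on a classical change of time.

\begin{lemma}\label{energy}
Let $H=G/(1+S)$ with $1+S>0$, and let $\mu\in\R$. Up to a change of time, the orbits of $H$ on $\{H=\mu\}$ are the orbits of $G-\mu(1+S)$ on its zero level.
\end{lemma}

\begin{proof}
We have $G-\mu(1+S)=(1+S)(H-\mu)$. So the two levels coincide, and on them the two vector fields differ by the factor $1+S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
View $z_1,\bar z_1,z_2,\bar z_2$ as independent variables in the unit polydisc. There the series $S$ converges uniformly and $|S|\leq1/2$. Hence $H$ is analytic, with quadratic part $\omega\cdot I$.

Fix $j$ large, and set $k_j=(p_j,q_j)$ and $\epsilon_j=-\omega_2-\omega_1p_j/q_j$. The numbers $\epsilon_j$ are positive and tend to $0$. The action $I_3$ is conserved. By Lemma~\ref{energy}, on $\{I_3=\epsilon_j,\ H=\mu\}$ the variables $(z_1,z_2)$ follow the orbits of
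\[ v_j\cdot(I_1,I_2)-\mu S,\qquad v_j=\omega_1(1,-p_j/q_j). \]
The flow of the first term is periodic, and $k_i\cdot v_j=0$ only for $i=j$. So the average of $S$ along this flow is
\[ S_j=2^{-j-1}I_1^{p_j/2}I_2^{q_j/2}\sin 2\pi(p_j\theta_1+q_j\theta_2). \]
The Hamiltonian $-S_j$ has solutions with $\theta_1=\theta_2=0$ and
\[ (\dot I_1,\dot I_2)=2^{-j}\pi\, I_1^{p_j/2}I_2^{q_j/2}\,k_j. \]
Choose $I_1^0,I_2^0\in(0,C\epsilon_j)$, with $C$ independent of $j$, such that $v_j\cdot(I_1^0,I_2^0)+\omega_3\epsilon_j=0$. The above solution starting at $(I_1^0,I_2^0)$ reaches $\max(I_1,I_2)=3/4$ at a finite time $t_j$.

The point $\theta=0$, $I=(I_1^0+\mu/\omega_1,I_2^0,\epsilon_j)$ lies on $\{H=\mu\}$. Let $\mu\to0^+$ with $j$ fixed. By the averaging theorem for periodic systems, the actions along its orbit stay within $O(\mu)$ of those of the averaged solution up to time $t_j/\mu$. For small $\mu$, this orbit therefore starts in $\{|I|\leq C\epsilon_j\}$ and reaches $\max(I_1,I_2)>1/2$.
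\end{proof}

\paraga We turn to Theorem~\ref{thm1}. The first step is to reduce the zero level of $h+P$ to a family of twist maps.

\begin{lemma}\label{coord}
There is a basis $k_1,\dots,k_n$ of $\Z^n$ with the following properties. For $I=Ek_1+yk_2+Jk_3$ near $0$, we have $\partial_Eh\neq0$, and the equation $h=0$ reads $E=-K_0(y,J)$ with $\partial_y^2K_0(0)>0$. Define $\alpha$ and $y_*(J)$ by
\[ \alpha=\partial_yK_0(0),\qquad \partial_yK_0(y_*(J),J)=\alpha,\qquad y_*(0)=0. \]
Then the curve $y=y_*(J)$ of $\{h=0\}$ has the form $I=Jv+O(J^2)$, and in case (E) all components of $v$ are positive.
\end{lemma}

\begin{proof}
In case (E), (A1) says that $\omega^\perp$ meets the open positive orthant. By (A2) we can choose $v\in\omega^\perp$ with $Q(v,v)\neq0$, lying in this orthant in case (E). By (A2) again, there is $\xi\in\omega^\perp$ with $Q(\xi,v)=0$ and $Q(\xi,\xi)\neq0$.

Consider the flag $\Pi_2=\langle\omega,\xi\rangle\subset\Pi_3=\langle\omega,\xi,v\rangle$. We recover $\R\xi$ as $\Pi_2\cap\omega^\perp$, and $\R v$ as the $Q$-orthogonal of $\xi$ in $\Pi_3\cap\omega^\perp$. These two lines vary continuously with the flag. So we may replace the flag by a nearby rational one, keeping $Q(\xi,\xi)\neq0$ and the positivity of $v$.

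Take a basis of $\Z^n$ such that $k_1,k_2$ span $\Pi_2$, $k_1,k_2,k_3$ span $\Pi_3$, and $k_1\cdot\omega\neq0$. As $v\notin\Pi_2$, we may change the sign of $k_3$ and multiply $v$ by a positive number so that the $J$-coordinate of $v$ is $1$. In the coordinates $(y,J)$ of $\Pi_3\cap\omega^\perp$, the Hessian of $K_0$ at $0$ is $Q/(k_1\cdot\omega)$, and the $y$-axis is $\R\xi$. Hence $\partial_y^2K_0(0)\neq0$ and the curve is tangent to $v$. Changing the sign of $k_1$ if needed makes $\partial_y^2K_0(0)$ positive.
\end{proof}

The angles conjugate to $E,y,J$ are
\[ t=k_1\cdot\theta,\qquad x=k_2\cdot\theta,\qquad \varphi=k_3\cdot\theta. \]
Our Hamiltonians will not depend on the remaining angles. The coordinates of $I$ along $k_4,\dots,k_n$ are then conserved, and we set them equal to zero. We work in a fixed real neighbourhood $\cN=\{|I|<r_0\}$ whose closure lies in $V$.

By a polynomial we mean a real polynomial on $\R^{2n}$ in case (E), and a real trigonometric polynomial with coefficients polynomial in $I$ in case (T). Let $\cB_2$ be the closure, for $|\,.\,|_V$, of the space of functions $(I\cdot I)^mg$, where $g$ is a polynomial depending on no angle other than $t,x$. Define $\cB_3$ in the same way with $t,x,\varphi$. These are separable Banach spaces, and their elements are $O(|I|^{2m})$. By the Weierstrass theorem and averaging over the other angles, they have the following property.
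\begin{itemize}
\item[(D)] A smooth function with compact support in $\cN\setminus\cT$, depending on no angle other than $t,x$, is a limit in $C^\infty(\cN)$ of elements of $\cB_2$. The same holds for $t,x,\varphi$ and $\cB_3$.
\end{itemize}

Put $Y=(y-y_*(J))/J$. Fix $\kappa,\rho>0$ so small that the region
\begin{equation}\label{region}
0<J<2\rho,\qquad |Y|\leq3\kappa,\qquad |E+K_0(y,J)|\leq\kappa J
\end{equation}
lies in $\cN$, and that on it
\[ C_0^{-1}J\leq|I|\leq C_0J,\qquad |\partial_Eh|\geq c,\qquad \partial_y^2K_0\geq 2c \]
for some constants $C_0,c>0$. In case (E) we also require $I_j\geq C_0^{-1}J$ for all $j$, which is possible by Lemma~\ref{coord}. These constants depend only on $h$ and $V$.

Let $P\in\cB_2$ with $|P|_V<\varepsilon_0$, where $\varepsilon_0$ is small, and let $G=h+P$. By the Schwarz lemma and Cauchy's estimates, $P=O(\varepsilon_0J^3)$ on (\ref{region}), in the $C^2$ norm with respect to $t$, $x$, $Y$ and $(E+K_0)/J$. So in this region the level $G=0$ is a graph $E=-K(t,x,y,J)$, with
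\[ K-K_0=O(\varepsilon_0J^3)\quad\text{in the $C^2$ norm with respect to }(t,x,Y). \]
With $t$ as time, the motion on this level is given by the periodic Hamiltonian $K$, and $J$ is conserved.

To apply Aubry--Mather theory, extend $K_0$ to all $y\in\R$ with $c\leq\partial_y^2K_0\leq C$. Multiply $K-K_0$ by a cut-off in $Y$ which equals $1$ for $|Y|\leq2\kappa$ and is supported in $|Y|<3\kappa$. The equations for $w=(x,y)$ become
\begin{equation}\label{eqs}
\dot x=\alpha+J\big(\nu_J(Y)+O(\varepsilon_0)\big),\qquad \dot Y=J\,O(\varepsilon_0).
\end{equation}
Here $\nu_J(0)=0$, $c\leq\nu_J'\leq C$, and the errors are estimated in $C^1$, uniformly in $J$. For small $\varepsilon_0$, the time-one map $\Phi_J$ is therefore an exact symplectic map of $\T\times\R$ with uniform positive twist. Trajectories starting in $|Y|\leq3\kappa/2$ do not see the cut-off during one unit of time. We set
\[ U_J=\{|Y|<\kappa\}\subset\T\times\R. \]

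Orbits of the lift of $\Phi_J$ correspond to stationary configurations $(x_i)_{i\in\Z}$ of the action defined by its generating function. A configuration is \emph{minimal} if no change of finitely many terms lowers the action. For $p/q$ in lowest terms, a \emph{$p/q$-minimizer} is a minimum of the action of one period among configurations with $x_{i+q}=x_i+p$. We use the following facts, from \cite{Ban88} for the first three and \cite{MM83} for the last.
\begin{itemize}
\item[(M1)] A minimal configuration with rotation number $p/q$ satisfies $|x_{i+l}-x_i-lp/q|<1$ for all $i,l$.
\item[(M2)] The $p/q$-minimizers exist, are minimal, and form a closed totally ordered set.
\item[(M3)] Two consecutive $p/q$-minimizers are joined by a minimal heteroclinic configuration going from the lower to the upper one.
\item[(M4)] A non-degenerate minimum of the periodic action gives a hyperbolic orbit.
\end{itemize}

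\begin{lemma}\label{local}
If $\varepsilon_0$ is small enough and
\begin{equation}\label{pq}
|p/q-\alpha|\leq c\kappa J/8,
\end{equation}
then every minimal orbit of $\Phi_J$ with rotation number $p/q$ lies in $U_J$.
\end{lemma}

\begin{proof}
Suppose that $Y_0\geq\kappa$, the case $Y_0\leq-\kappa$ being symmetric. Let $l=\lceil 8/(c\kappa J)\rceil$. Since $lJ$ is bounded, (\ref{eqs}) gives $Y\geq\kappa/2$ up to time $l$ when $\varepsilon_0$ is small. During this time $\dot x\geq\alpha+c\kappa J/4$. Hence $x_l-x_0-lp/q\geq lc\kappa J/8\geq1$, which contradicts (M1).
\end{proof}

\paraga We now choose $P$, using an elementary form of transversality.

\begin{lemma}\label{sard}
Let $\cB$ be a Banach space, $d<d'$, and let $\Psi$ be a $C^1$ map from a neighbourhood of $(P_0,s_0)\in\cB\times\R^d$ to $\R^{d'}$. Assume that $\partial_P\Psi(P_0,s_0)$ is onto. Then there are an open neighbourhood $\mathcal U$ of $P_0$ and a compact neighbourhood $\mathcal D$ of $s_0$ such that, for every $e\in\R^{d'}$, the set
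\[ \{P\in\mathcal U \;|\; e\in\Psi(P,\mathcal D)\} \]
is closed and nowhere dense in $\mathcal U$. If $\Psi$ is linear in $P$, one can take $\mathcal U=\cB$.
\end{lemma}

\begin{proof}
Choose a subspace $\cB'$ of dimension $d'$, and then the neighbourhoods, so that $\partial_P\Psi|_{\cB'}$ is invertible on $\mathcal U\times\mathcal D$. The set is closed because $\mathcal D$ is compact. For $P$ in a given translate of $\cB'$, the solutions $(P,s)$ of $\Psi=e$ lie in a $C^1$ manifold of dimension $d$. Its projection to that translate has measure zero.
\end{proof}

We always apply this lemma to maps built from finitely many compact pieces of orbits and of invariant manifolds. Their derivative in $P$ is continuous for a $C^r$ norm on a compact subset of $\cN$. By (D), and because the target has finite dimension, \emph{surjectivity can be tested on smooth compactly supported variations}. A variation $\delta P$ changes $K$ by $\delta P/\partial_EG$ to first order. So we may test it on arbitrary smooth variations of $K$ with compact support in $\{0<J<2\rho,\ |Y|<2\kappa\}$.

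Two hyperbolic periodic orbits of $\Phi_J$ in $U_J$, possibly equal, are called \emph{related} if each is joined to the other by a transverse heteroclinic (or homoclinic) orbit contained in $U_J$. This relation is transitive by the inclination lemma, and it persists when $J$ varies slightly.

During one unit of time, $\varphi$ increases by
\[ \Omega_J(w)=\int_0^1\partial_JK\,dt, \]
where the integral is taken along the trajectory of $w$. The \emph{angle} $\Omega_a$ of a periodic point $a$ is the sum of $\Omega_J$ over its orbit.

\begin{lemma}\label{generic}
For a residual set of $P$ in the ball $\{|P|_V<\varepsilon_0\}$ of $\cB_2$, the following holds for every $J\in(0,2\rho)$.
\begin{itemize}
\item[(i)] If $p/q$ satisfies (\ref{pq}), the $p/q$-minimizers form finitely many orbits. These are hyperbolic and all related, and infinitely many periodic orbits are related to them.
\item[(ii)] At most one hyperbolic periodic orbit in $U_J$ has a rational angle.
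\end{itemize}
\end{lemma}

\begin{proof}
Fix $p/q$. Consider $P$, a value of $J$ satisfying (\ref{pq}), and an orbit $w_i=(x_i,y_i)$ of one of two types: a $p/q$-minimizer, or a minimal heteroclinic orbit between hyperbolic $p/q$-minimizers. It lies in $U_J$ by Lemma~\ref{local}. Call the triple $(P,J,(w_i))$ \emph{bad} if the orbit is not hyperbolic (first type) or not transverse (second type).

\emph{A function of one variable.} The second variation of the action at $(x_i)$ is non-negative on $\ell^2(\Z)$. Consider a Jacobi field on $[0,q]$ vanishing at both ends, or a Jacobi field on a half-line vanishing at $0$ and decaying exponentially. Its extension by zero has zero second variation, so it lies in the kernel. It then solves the three-term Jacobi equation on all of $\Z$, and hence it is zero.

For the first type, it follows that $\partial x_q/\partial y_0\neq0$. So the equation
\[ \Phi_J^q(x,y^+(x))=(x+p,y^-(x)) \]
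defines functions $y^\pm$ near $x_0$, with $y^\pm(x_0)=y_0$. For the second type, it follows that the stable and unstable manifolds at $w_0$ are not vertical, and we write them as graphs $y^+(x)$ and $y^-(x)$. In both cases these functions continue smoothly to nearby $(P,J)$. Put
\[ \Delta=y^--y^+,\qquad \Psi(P,x,J)=(\Delta,\partial_x\Delta,\partial_x^2\Delta). \]

Let $W(x)$ be the action of the broken orbit which arrives at $(x,y^-(x))$ and leaves from $(x,y^+(x))$. For the first type it is taken over one period. For the second type we subtract the action of $(x_i)$ term by term, and the series converges exponentially. Then $W'=\Delta$, and $W$ has a minimum at $x_0$; for the second type this follows from minimality by truncation.

If $W''(x_0)>0$, the triple is not bad. For the second type this is the definition of transversality. For the first type it follows from (M4), since we have just seen that the second variation with $x_0$ fixed is positive definite. So at a bad triple $W''(x_0)=0$, and then $W'''(x_0)=0$ because $x_0$ is a minimum. That is, $\Psi=0$.

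The same map $\Psi$ vanishes at all nearby bad triples of the same type, where orbits are compared in the uniform distance. Indeed, an orbit uniformly close to a heteroclinic one lies on the continuations of the same pieces of invariant manifolds.

\emph{Surjectivity.} Let $\gamma$ be a smooth function on the cylinder, equal near $w_0$ to a given function $\gamma_0(x)$. We take its support so small that it avoids the closure of the rest of the orbit. Let $\chi$ be smooth, supported in $(0,1)$, with integral $1$, and let $\phi^t$ be the flow of $K$ from time $0$. Adding $\eta\chi(t)\,\gamma\circ(\phi^t)^{-1}$ to $K$ composes $\Phi_J$ on the right with the time-$\eta$ map of $\gamma$. Near $w_0$ this map is $(x,y)\mapsto(x,y-\eta\gamma_0'(x))$. So $\Delta$ becomes $\Delta-\eta\gamma_0'$. As $\gamma_0$ is arbitrary, $\partial_P\Psi$ is onto.

Lemma~\ref{sard} now applies with $d=2$ and $d'=3$. The bad triples form a separable metric space, because their orbits are asymptotic to $q$-periodic sequences at both ends. So countably many of the above neighbourhoods cover them, and the set of $P$ occurring in a bad triple is meagre. We remove this set for every $p/q$.

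For the remaining $P$, the minimizers are hyperbolic, hence isolated, hence finite in number on the cylinder. By (M2) and (M3), a finite chain of transverse heteroclinic orbits leads from a minimizer $(x_i)$ to $(x_i+1)$ through all the intermediate ones. On the cylinder this is a cycle through all minimizing orbits. With the Birkhoff--Smale theorem, this proves (i).

For (ii), let $a,a'$ lie on distinct hyperbolic periodic orbits in $U_{J_0}$. Their continuations define $\Psi(P,J)=(\Omega_a,\Omega_{a'})$. Adding $(J-J_0)\gamma(t,w)$ to $K$ near $J=J_0$ leaves $\Phi_{J_0}$ unchanged. It adds to each angle the integral of $\gamma$ over the corresponding closed trajectory. These trajectories are disjoint, so $\partial_P\Psi$ is onto. We apply Lemma~\ref{sard} with $d=1$, $d'=2$ and every $e\in\Q^2$, and conclude by a countable cover as before.
\end{proof}

From now on $P$ is fixed as in Lemma~\ref{generic}, with norm as small as we wish.

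\paraga Let $S\in\cB_3$ with $|S|_V<1/2$, and let $H$ be given by (\ref{form}). Restrict $J$ to a compact subset of $(0,2\rho)$. By Lemma~\ref{energy}, for small $\mu$ the motion on $\{H=\mu\}$, with $t$ as time, has Hamiltonian
\[ K-\mu\,\frac{1+S}{\partial_EG}+O(\mu^2). \]
For $|Y|\leq3\kappa/2$, its time-one map is
\begin{equation}\label{Fmu}
F_\mu(w,\varphi,J)=\big(\Phi_J(w)+O(\mu),\ \varphi+\Omega_J(w)+O(\mu),\ J+\mu b_J(w,\varphi)+O(\mu^2)\big).
\end{equation}
The errors are estimated in $C^1$, and
\[ b_J(w,\varphi)=\int_0^1\frac{\partial_\varphi S}{\partial_EG}\,dt \]
is computed along the trajectory of $K$. The function $b_J$ is linear in $S$ and has zero mean in $\varphi$. If $S$ is a polynomial, $b_J$ is a trigonometric polynomial in $\varphi$.

Substitute $J=J_1+\mu r$ in (\ref{Fmu}). As $(J_1,\mu)\to(J_0,0)$, the resulting map converges, in $C^1$ on compact sets, to
\begin{equation}\label{limit}
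T(w,\varphi,r)=\big(\Phi(w),\ \varphi+\Omega(w),\ r+b(w,\varphi)\big),
\end{equation}
where we have dropped the index $J_0$. We first construct the drift for this skew product, which commutes with translations in $r$. We write $\zeta=(\varphi,r)$.

Let $a$ be a hyperbolic periodic point of period $\tau$ whose orbit lies in $U_{J_0}$. We only consider pieces of its invariant manifolds whose orbits converge to that of $a$ inside $U_{J_0}$. On the fibre over $a$, the map $T^\tau$ acts by
\[ g(\varphi,r)=(\varphi+\Omega_a,\ r+B(\varphi)), \]
where $B$ has zero mean. For $w\in W^s(a)$, the orbit of $(w,\zeta)$ is forward asymptotic to that of $(a,\pi_w^+\zeta)$, where
\[ \pi_w^+(\varphi,r)=\Big(\varphi+\vartheta,\ r+\sum_{i\geq0}\big[b(\Phi^iw,\varphi_i)-b(\Phi^ia,\psi_i)\big]\Big),\quad
\vartheta=\sum_{i\geq0}\big[\Omega(\Phi^iw)-\Omega(\Phi^ia)\big]. \]
Here $\varphi_i$ and $\psi_i$ are the $\varphi$-coordinates of $T^i(w,\varphi,r)$ and $T^i(a,\varphi+\vartheta,r)$. The series converge exponentially, and so do their derivatives with respect to $w\in W^s(a)$, $\varphi$ and $J_0$.

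Using backward orbits, we define $\pi_w^-$ for $w\in W^u(a)$ in the same way. The \emph{leaf} with label $\zeta$ is the curve
\[ \ell_a(\zeta)=\{(w,(\pi_w^-)^{-1}\zeta) \;|\; w\in W^u(a)\}. \]

\begin{lemma}\label{incl}
Let $\Gamma$ be a $C^1$ graph over an arc which crosses $W^s(a)$ transversally at $w$, and let $(w,\zeta)\in\Gamma$. Let $D$ be a compact local unstable manifold of $a$, and let $\eta>0$. For all large $l$, the curve $T^{l\tau}(\Gamma)$ contains an arc which is $\eta$-close in $C^1$ to the part of $\ell_a(g^l\pi_w^+\zeta)$ over $D$.

The threshold for $l$ is uniform if $w$ stays in a compact piece of $W^s(a)$, the slope of $\Gamma$ is bounded, and the base arc is uniformly transverse over a fixed length on each side of $w$.
\end{lemma}

\begin{proof}
Put $N=l\tau$, and take local coordinates $(u,s)$ at $a$ whose axes are the unstable and stable manifolds. The usual inclination lemma gives a sub-arc of the base whose $N$-th image is a graph over $D$, converging to $D$ in $C^1$. Let $w_i(u)$, $0\leq i\leq N$, be the orbit ending at the point of this graph with coordinate $u$. For some $\lambda<1$,
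\[ |w_i(u)-\Phi^i(w)|+|\partial_uw_i(u)|\leq C\lambda^{N-i},\qquad |w_i(u)-\Phi^{i-N}(u,0)|\leq C\lambda^i. \]

We compare two orbits of $T$. The first starts on $\Gamma$ over $w_0(u)$. The second ends at time $N$ on $\ell_a(g^l\pi_w^+\zeta)$ over $(u,0)$. At time $\lfloor N/2\rfloor$, both are $O(\lambda^{N/2})$-close to the orbit of $(a,\pi_w^+\zeta)$, by the first estimate and the definition of $\pi^\pm$. Summing the increments in (\ref{limit}) over the remaining times and using the second estimate, we find that they are $O(N\lambda^{N/2})$-close at time $N$.

For both orbits, the $u$-derivatives of the increments at time $i$ are $O(\lambda^{N-i})$, and those of the initial values are $O(\lambda^N)$. For fixed $N-i$, the difference between the derivatives of the two increments tends to $0$, by the $C^1$ convergence in the base. This gives $C^1$ closeness. All these estimates are uniform under the stated conditions.
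\end{proof}

Let $w_*\in W^u(a)\cap W^s(a)$ be a transverse homoclinic point with orbit in $U_{J_0}$. Its scattering map is
\[ \sigma=\pi_{w_*}^+\circ(\pi_{w_*}^-)^{-1},\qquad \sigma(\varphi,r)=(\varphi+\Omega_*,\ r+B_*(\varphi)), \]
where $B_*$ has zero mean. If $\Omega_a\notin\Z$, we set
\begin{equation}\label{mel}
\mathfrak m(a,w_*)=\hat B_*(1)-\frac{e^{2\pi i\Omega_*}-1}{e^{2\pi i\Omega_a}-1}\,\hat B(1)\in\C,
\end{equation}
where hats denote Fourier coefficients.

A \emph{box} at a hyperbolic periodic point is a small chart $(u,s)\in[-3,3]^2$ in which $\{s=0\}$ and $\{u=0\}$ are local unstable and stable manifolds. Let $L$ be such that, in the boxes considered, all leaves over $\{s=0\}$ satisfy $|d\varphi/du|,|dr/du|\leq L-2$. An \emph{admissible curve} in a box is a $C^1$ graph $u\mapsto(s,\varphi,r)$ over $[-1,1]$ with
\[ |s|,|s'|\leq1,\qquad |\varphi'|,|r'|\leq L. \]
A \emph{strictly admissible curve} is a $C^1$ graph over $[-2,2]$ with $|s|,|s'|\leq1/2$ and $|\varphi'|,|r'|\leq L-1$.

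\begin{lemma}\label{climb}
Assume that $S$ is a polynomial, that $\Omega_a$ is irrational and that $\mathfrak m(a,w_*)\neq0$. Fix boxes at two periodic points $a^-,a^+$ related to $a$. Then there is $N_0$ with the following property. Every admissible curve at $a^-$ with $r(0)=0$ contains an arc which is mapped by some $T^N$, $N\leq N_0$, onto a strictly admissible curve at $a^+$ on which $r\geq2$. The intermediate iterates lie over $U_{J_0}$.
\end{lemma}

\begin{proof}
As $B$ is a trigonometric polynomial with zero mean, we can write $B=\beta(\cdot+\Omega_a)-\beta$ with $\beta$ a trigonometric polynomial. Then $R(\varphi,r)=r-\beta(\varphi)$ is invariant under $g$. The function $M=R\circ\sigma-R$ depends only on $\varphi$ and has zero mean. Its first Fourier coefficient is (\ref{mel}), so $M_0=\max M>0$.

Let $D$ be a small local unstable manifold of $a$. Replacing $w_*$ by a backward iterate under $\Phi^\tau$ only translates $M$, so we may assume that $w_*$ is interior to $D$. The interior of $D$ also contains a transverse intersection with the stable manifold of the orbit of $a^+$. Call a curve \emph{good with label $\zeta$} if it is $\eta$-close in $C^1$ to the part of $\ell_a(\zeta)$ over $D$. For small $\eta$, Lemma~\ref{incl} gives four moves. Each consists in iterating a sub-arc, for a time which is bounded independently of the curve once $\eta$ is fixed.

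\emph{Entering.} By the inclination lemma for $\Phi^{-1}$, the stable manifold of the orbit of $a$ contains an arc $C^1$-close to $\{u=0\}$ in the box at $a^-$. The base of every admissible curve crosses this arc, with uniform transversality. So every admissible curve at $a^-$ yields a good curve.

\emph{Waiting.} A good curve with label $\zeta$ crosses the local stable manifold of $a$, at a point whose image under $\pi^+$ is $\zeta'=\zeta+O(\eta)$. So it yields good curves with labels $g^l\zeta'$ for all large $l$. As $\Omega_a$ is irrational, a bounded value of $l$ puts the new label in the open set $\{M>M_0/2\}$. The value of $R$ at the label changes by $O(\eta)$.

\emph{Jumping.} A good curve with label $\zeta=(\varphi,r)$ also crosses $W^s(a)$ near $w_*$, at a point whose image under $\pi^+$ is $\sigma\zeta+O(\eta)$. So it yields a good curve whose label has $R$-value $R(\zeta)+M(\varphi)+O(\eta)$.

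\emph{Leaving.} A good curve crosses the stable manifold of the orbit of $a^+$ with uniform transversality. So it yields a strictly admissible curve at $a^+$.

The constants in $O(\eta)$ depend neither on $\eta$ nor on the label. Fix $\eta$ so small that waiting and then jumping raises $R$ by at least $M_0/4$. Entering and leaving take a bounded time, so they change $r$ by a bounded amount. Also $R-r$ is bounded. It is therefore enough to enter, to wait and jump a large fixed number of times, and to leave. The arcs used follow local invariant manifolds and connecting orbits contained in $U_{J_0}$, as closely as we wish, and this gives the last assertion.
\end{proof}

\paraga It remains to choose $S$ and to return to the map $F_\mu$.

\begin{lemma}\label{dense}
Let $0<\delta<\rho$. Let $\mathcal S_\delta$ be the set of $S$ for which $H$ has an orbit segment in $\cN$ joining $\{|I|<2C_0\delta\}$ and $\{|I|>\rho/C_0\}$. Then $\mathcal S_\delta$ is open and dense in the ball $\{|S|_V<1/2\}$ of $\cB_3$.
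\end{lemma}

\begin{proof}
Openness follows from the continuous dependence of solutions on the vector field. For density, fix a rational $p/q$ so close to $\alpha$ that (\ref{pq}) holds for all $J\geq\delta/2$. Below, ``minimizer'' means $p/q$-minimizer.

\emph{A finite cover.} Let $J_0\in[\delta,\rho]$. By Lemma~\ref{generic}, there are two distinct periodic orbits which are related to the minimizers and have irrational angles. Pick points $a,a'$ on them, and transverse homoclinic points $w_*,w_*'$ of $a,a'$ with orbits in $U_{J_0}$. These objects continue to a compact interval $\cJ\subset(\delta/2,2\rho)$ with $J_0$ in its interior, on which neither angle is an integer.

A limit of minimizers is a minimizer. So if $\cJ$ is small, every minimizer at $J\in\cJ$ is the continuation of a minimizer at $J_0$. Hence for every $J\in\cJ$, the points $a(J)$ and $a'(J)$ are related to the minimizers of $\Phi_J$. By Lemma~\ref{generic}(ii), at least one of them has an irrational angle.

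The quantity $\mathfrak m(a,w_*)$ is $C^1$ in $(S,J)$ and linear in $S$. We claim that at $J_0$ it maps $\cB_3$ onto $\C$. By (D) we may test this on a smooth $S$. Take it supported near the trajectory of $w_*$ for $0<t<1$, for all $\varphi$. Then $B=0$, and $B_*$ is a translate of $b_{J_0}(w_*,\cdot)$. The latter can be made equal to $\cos2\pi\varphi$ or to $\sin2\pi\varphi$, which proves the claim. The same holds for $(a',w_*')$.

We apply the linear case of Lemma~\ref{sard} with $d=1$ and $d'=2$. After shrinking $\cJ$, there is an open and dense set of $S$ for which neither $\mathfrak m(a,w_*)$ nor $\mathfrak m(a',w_*')$ vanishes on $\cJ$.

Cover $[\delta,\rho]$ by the interiors of finitely many such intervals $\cJ_i$, and let $a_i(J)$ be the branch $a(J)$ attached to $\cJ_i$. The intersection of the corresponding open dense sets is open and dense, so the polynomials in it are dense in $\cB_3$. Let $S$ be one of them, with $|S|_V<1/2$. We show that $S\in\mathcal S_\delta$.

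\emph{One step of the drift.} Choose boxes at the points $a_i(J)$, depending smoothly on $J$ near $\cJ_i$. By compactness, one constant $L$ serves for all of them. For $\mu>0$, define an \emph{$i$-curve} to be a $C^1$ graph $u\mapsto(s,\varphi,J)$ over $[-1,1]$, in the $i$-th family of boxes, such that
\[ |s|,|s'|\leq1,\qquad |\varphi'|\leq L,\qquad |J'|\leq L\mu. \]
Its \emph{height} is $J(0)$. We claim that there is a constant $C_1$ such that, for all small $\mu$ and all $i,j$:
\begin{quote}
every $i$-curve of height $J_1\in\cJ_i\cap\cJ_j$ contains an arc which an iterate of $F_\mu$ maps onto a $j$-curve of height in $[J_1+\mu,J_1+C_1\mu]$.
\end{quote}
By compactness, it suffices to prove this for $J_1$ near a given $J_0\in\cJ_i\cap\cJ_j$. At $J_0$, the points $a_i$, $a_j$, and a periodic point with irrational angle and $\mathfrak m\neq0$, are all related to the minimizers. So Lemma~\ref{climb} applies with $a^-=a_i(J_0)$ and $a^+=a_j(J_0)$.

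In the variable $r=(J-J_1)/\mu$, our $i$-curve is admissible and has $r(0)=0$. So it contains an arc $\Gamma$ such that $T^N(\Gamma)$ is strictly admissible with $2\leq r\leq C$, for some $N\leq N_0$. Written in the box coordinates and the variable $r$, the maps $F_\mu^N$ converge to $T^N$ in $C^1$ along these arcs as $(J_1,\mu)\to(J_0,0)$. The convergence is uniform because $N\leq N_0$. The margins in the definition of strict admissibility then show that $F_\mu^N(\Gamma)$ contains a $j$-curve on which $1\leq r\leq C+1$. This proves the claim.

\emph{Conclusion.} Take $\mu$ so small that, for each $J_1\in[\delta,\rho]$, some $\cJ_j$ contains $[J_1,J_1+C_1\mu]$. Start from an $i$-curve on which $J\equiv\delta\in\cJ_i$, and apply the claim repeatedly, each time with such an index $j$. After at most $1+\rho/\mu$ steps the height exceeds $\rho$. Each curve lies in an iterate of the previous one. So an orbit of $F_\mu$ goes from $J=\delta$ to $J>\rho$. The corresponding orbit of $H$ stays in the region (\ref{region}), and it joins $\{|I|\leq C_0\delta\}$ and $\{|I|>\rho/C_0\}$.
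\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By Lemma~\ref{dense} and Baire's theorem, there are arbitrarily small $S\in\cB_3$ which belong to $\mathcal S_{\rho/j}$ for all $j\geq2$. For such $S$, orbits of $H$ join every neighbourhood of $\cT$ to $\{|I|>\rho/C_0\}$. As the direction of time does not matter, $\cT$ is Lyapunov unstable with $\rho_0=\rho/C_0$. Finally,
\[ f=H-h=\frac{P-hS}{1+S} \]
is holomorphic on $V$ and is $O(|I|^{2m})$. It satisfies $|f|_V\leq2(|P|_V+|h|_V|S|_V)$, which is less than $\varepsilon$ when $P$ and $S$ are small enough.
\end{proof}

\begin{proof}[Proof of the corollaries]
For all small $\eta\neq0$, the function $h+\eta\,I\cdot I$ satisfies (A2), since $\dim\omega^\perp\geq2$. Applying Theorem~\ref{thm1} to it gives Corollary~\ref{cor1}.

For Corollary~\ref{cor2}, we may assume $m\geq3$. Birkhoff normalization gives a polynomial $h$ and an analytic symplectic map $\Xi$, defined near $\cT$ and preserving $\cT$, such that $H\circ\Xi=h(I)+O(|I|^m)$. Take $f$ from Theorem~\ref{thm1} and set $\tilde H=(h+f)\circ\Xi^{-1}$.
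\end{proof}

\section{Further comments}\label{comments}

\paraga The restriction on the dimension cannot be relaxed. If $n=2$ and $Q$ does not vanish on $\omega^\perp$, then $\cT$ is stable for $h+f$ whenever $f=O(|I|^3)$, by the KAM argument recalled in the introduction. Likewise (A1) is necessary for an equilibrium whose frequencies are all non-zero.

\paraga We have not proved Arnold's conjecture in its generic form. The Hamiltonians (\ref{form}) are special, since $J$ is still conserved on their zero energy level. The escaping orbits lie on levels $\mu\neq0$ which tend to zero. The proof also gives no bound on the escape time. For a Diophantine torus with convex $h$, this time is at least doubly exponential in a negative power of the initial distance, by \cite{MG95}.

\paraga The argument uses the conservation of energy in an essential way. It therefore does not apply to elliptic fixed points of analytic symplectic maps of $\R^4$, which correspond to a single energy level of a system with three degrees of freedom. We do not know whether such a fixed point can be unstable when its frequency is Diophantine.

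\end{document}
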